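\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cR}{{\mathcal R}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Regularity of flat flame fronts]
{Uniform regularity of flat flame fronts in a two-phase singular perturbation problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that flat reaction fronts of the combustion equation
\[\partial_tu-\Delta u=-\eps^{-1}\beta(u/\eps)\]
are $C^{1,\mu}$ for every $\mu<1$, with bounds independent of $\eps$ and with no sign condition on $u$. It follows that, in every dimension, sign-changing ancient solutions of linear growth are stationary and one dimensional, and that the free boundary of the singular limit is regular wherever the negative phase is nondegenerate.
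\end{abstract}

\maketitle

\section{Main result}

This paper takes up a regularity question arising from the work of Caffarelli, Lederman and Wolanski \cite{CLW1,CLW2} on the equation
\begin{equation}\label{eq}
\partial_tu-\Delta u+\beta_\eps(u)=0,\qquad \beta_\eps(s)=\eps^{-1}\beta(s/\eps),
\end{equation}
a model for flames with high activation energy \cite{BCN,CV}. Here $\beta$ is Lipschitz on $\R$, positive in $(0,1)$ and zero elsewhere, and $\int\beta=1/2$. We also assume that the reaction is of first order:
\begin{equation}\label{first order}
\beta'\geq c_0>0\quad\mbox{a.e. in a right neighborhood of }0.
\end{equation}

Bounded solutions of \eqref{eq} are locally Lipschitz in $x$, uniformly in $\eps$ \cite{C2}. Their limits as $\eps\to0$ are caloric where they do not vanish. It was shown in \cite{CLW1,CLW2} that the limits satisfy
\begin{equation}\label{FBC}
|\nabla u^+|^2-|\nabla u^-|^2=1\quad\mbox{on }\partial\{u>0\}
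\end{equation}
in a pointwise or viscosity sense, under suitable hypotheses. The question is whether this free boundary is regular, and whether the fronts that approximate it are regular uniformly in $\eps$.

The planar solutions of \eqref{FBC} correspond to the profiles $\Phi_\gamma$, $\gamma\geq0$, defined by
\[\Phi_\gamma''=\beta_\eps(\Phi_\gamma),\qquad \Phi_\gamma(0)=\eps,\qquad \Phi_\gamma'(0)=\alpha(\gamma):=\sqrt{1+\gamma^2}.\]
The slope of $\Phi_\gamma$ at $-\infty$ is $\gamma$, and $\Phi_\gamma$ changes sign exactly when $\gamma>0$. We write $X=(x,t)$, $x=(x',x_n)\in\R^n$, $Q_r(X)=B_r(x)\times(t-r^2,t]$ and $Q_r=Q_r(0)$. Cylinders in the variables $(x',t)$ are denoted by $Q_r'$, and $C^{1+\mu}$ is the parabolic H\"older space $C^{1+\mu,(1+\mu)/2}$.

\begin{thm}\label{main}
Given $L>0$ and $\mu,\lambda\in(0,1)$, there are positive constants $\delta_*$ and $C$, depending only on $n,\beta,L,\mu,\lambda$, with the following property. Let $u$ solve \eqref{eq} in $Q_1$, with $\eps\leq\delta_*$, $|u|\leq L$ and
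\begin{equation}\label{slab}
u>\eps\ \mbox{ in }Q_1\cap\{x_n\geq\delta_*\},\qquad u<\eps/2\ \mbox{ in }Q_1\cap\{x_n\leq-\delta_*\}.
\end{equation}
Then for each $s\in[\lambda,1]$ the level set $\{u=s\eps\}$ coincides in $Q_{1/2}$ with a graph $\{x_n=h_s(x',t)\}$, where
\[\|h_s\|_{C^{1+\mu}(Q_{1/2}')}\leq C,\qquad |h_s-h_1|\leq C\eps.\]
Moreover, for each $X\in\{u=\eps\}\cap Q_{1/2}$ there are a unit vector $e$ and $\gamma\in[0,C]$ such that
\begin{equation}\label{expansion}
\sup_{(y,\tau)\in Q_r(X)}\big|u(y,\tau)-\Phi_\gamma((y-x)\cdot e)\big|\leq Cr^{1+\mu}\quad\mbox{for }\eps\leq r\leq1/4.
\end{equation}
\end{thm}

The negative phase may be of unit size, very small or absent, and the constants are the same in all cases. The next two results need no flatness hypothesis.

\begin{coro}\label{Liouville}
Let $u$ solve \eqref{eq} with $\eps=1$ in $\R^n\times(-\infty,0]$, and assume
\begin{equation}\label{growth}
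|u(x,t)|\leq C(1+|x|+|t|^{1/2}).
\end{equation}
If $u$ takes both signs, then $u(x,t)=\Phi_\gamma((x-x_0)\cdot e)$ for some $\gamma>0$, some $x_0\in\R^n$ and some unit vector $e$.
\end{coro}

\begin{coro}\label{limit}
Let $u_k$ solve \eqref{eq} in an open subset of $\R^{n+1}$, with $\eps_k\to0$, and let $u_k\to u$ locally uniformly. Suppose that
\[u(X_0)=0,\qquad \limsup_{r\to0}\ r^{-1}\sup_{Q_r(X_0)}u^->0.\]
Then for each $\mu<1$ there is a neighborhood of $X_0$ in which $\{u=0\}$ is a $C^{1+\mu}$ graph in a spatial direction, separating $\{u>0\}$ from $\{u<0\}$. Condition \eqref{FBC} holds at every point of this graph, and the fronts $\{u_k=\eps_k\}$ converge to it in $C^{1+\mu}$.
\end{coro}

Corollary \ref{Liouville} is a theorem of De Giorgi type which holds in all dimensions and assumes no monotonicity or stability. Neither hypothesis can be omitted, as is shown by the positive solutions of $u'(t)=-\beta(u)$ and by sign-changing travelling waves. Condition \eqref{first order} is not needed in the corollaries, see Remark \ref{general}.

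The closest earlier results are the following. Audrito and Serra \cite{AS} proved $C^{1,\alpha}$ interface estimates for nonnegative stationary solutions of \eqref{eq}. For the limit problem, flat free boundaries were treated by Andersson and Weiss \cite{AW} in the parabolic one-phase case, and regularity was studied by Lederman and Wolanski \cite{LW} in the elliptic two-phase case. Kriventsov and Soria-Carro \cite{KS} consider a parabolic two-phase problem with a different transmission condition. The uniform Lipschitz bound has recently been extended to fully nonlinear elliptic equations \cite{NST}. To our knowledge, both corollaries were open, and Theorem \ref{main} is new even for nonnegative time-dependent solutions and for sign-changing stationary ones.

The proof rests on an improvement of flatness in the manner of Savin \cite{S} and De Silva \cite{D}. As in De Silva, Ferrari and Salsa \cite{DFS}, the linearized problem is a transmission problem. The improvement holds only while the flatness exceeds a power of $\eps/r$. Iteration down to a threshold of this kind was used by K. Wang \cite{W} to get uniform Lipschitz interfaces in a competition system. Here we build barriers from the exact profiles, which allows the threshold $(\eps/r)^N$ with $N$ arbitrary. The iteration therefore ends with an error much smaller than the width of the front, and standard interior estimates cover the remaining scales.

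One may expect uniform bounds for higher derivatives of $h_s$ when $\beta$ is smooth on $[0,1]$. We do not prove such bounds here.

\section{Proof of main results}

We use the following conventions.
\begin{enumerate}
\item $\cH=\partial_t-\Delta$, $F(s)=\int_0^s\beta$ and $s^\pm=\max\{\pm s,0\}$. The parabolic boundary is denoted by $\partial_p$.
\item If $u$ solves \eqref{eq}, then $r^{-1}u(x+ry,t+r^2\tau)$ solves it with $\eps/r$ in place of $\eps$. This is the only rescaling we use.
\item We fix $\kappa\in(0,\min\{\lambda,1/2\})$ such that $\beta$ is nondecreasing on $(-\infty,2\kappa]$.
\end{enumerate}
Since $\beta_\eps$ is Lipschitz, the comparison principle holds for \eqref{eq} in bounded cylinders. For any solution $u$, the functions $u$, $u^+$ and $u^-$ are subcaloric.

Two known results will be needed. The first is the uniform Lipschitz estimate of \cite{C2,CLW1}.

\begin{prop}\label{Lip}
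If $u$ solves \eqref{eq} in $Q_1$, $\eps\leq1$ and $|u|\leq L$, then
\[|u(x,t)-u(y,\tau)|\leq C(n,\beta,L)\big(|x-y|+|t-\tau|^{1/2}\big)\quad\mbox{in }Q_{7/8}.\]
\end{prop}

To include the top of the cylinder, continue $u$ past $t=0$ on a slightly smaller ball with time independent lateral data.

The second is the inequality of Beckner, Kenig and Pipher that underlies Caffarelli's monotonicity formula \cite{C1}, see \cite{CK} and \cite[Chapter 12]{CS}. Let $G$ be the standard Gaussian measure on $\R^n$, and let $\cR(f)=\int|\nabla f|^2dG\big/\int f^2dG$.

\begin{prop}\label{BKP}
If $f_+,f_-\geq0$ are Lipschitz, neither vanishes identically and $f_+f_-\equiv0$, then $\cR(f_+)+\cR(f_-)\geq2$.
\end{prop}

We also record some elementary estimates.

\begin{lem}\label{decay}
If $u$ solves \eqref{eq} and $u\leq\eps/2$ in $Q_r(X)$, then $u(X)\leq C\eps e^{-cr/\eps}$.
\end{lem}
\begin{proof}
We may assume $X=0$ and $r\geq\eps$. By \eqref{first order}, $\beta(s)\geq c_1^2s$ on $[0,1/2]$ for some $c_1>0$, so $(\cH+c_1^2\eps^{-2})u^+\leq0$. Now compare $u^+$ with
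\[\eps e^{-c_1^2(t+r^2)/\eps^2}+2\eps e^{-c_1r/(\sqrt n\eps)}\sum_i\cosh(c_1x_i/\eps).\qedhere\]
\end{proof}

\begin{lem}\label{profile}
The function $\Phi_\gamma$ is convex and increasing, it equals $\eps+\alpha(\gamma)s$ for $s\geq0$, and
\begin{equation}\label{first integral}
\Phi_\gamma'=\sqrt{\gamma^2+2F(\Phi_\gamma/\eps)}.
\end{equation}
With constants depending only on $\beta$, we have
\begin{gather}
\eps^{-1}\Phi_\gamma^+(s)+\eps\Phi_\gamma''(s)+|\Phi_\gamma'(s)-\gamma|\leq Ce^{cs/\eps}\quad\mbox{for }s\leq0,\label{tail}\\
|\Phi_{\tilde\gamma}(s)-\Phi_\gamma(s)|\leq|\tilde\gamma-\gamma||s|\quad\mbox{for all }s,\label{Lip gamma}
\end{gather}
and, for $|s|\leq1$ and $\eps\leq1$,
\begin{equation}\label{diff gamma}
\Phi_{\tilde\gamma}(s)-\Phi_\gamma(s)=(\alpha(\tilde\gamma)-\alpha(\gamma))s^+-(\tilde\gamma-\gamma)s^-
+O\big(\sqrt\eps\,|\tilde\gamma-\gamma|+e^{-c/\sqrt\eps}\big).
\end{equation}
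\end{lem}
\begin{proof}
Identity \eqref{first integral} is the first integral of the equation. Since $cs^2\leq F(s)\leq Cs^2$ on $[0,1]$, it gives $\Phi_\gamma'\geq c\Phi_\gamma^+/\eps$ and $0\leq\Phi_\gamma'-\gamma\leq C\Phi_\gamma^+/\eps$ on $(-\infty,0]$. This implies \eqref{tail}.

The last two statements are clear for $s\geq0$. Let $s\leq0$ and $\gamma<\tilde\gamma$. By \eqref{first integral}, $\Phi_{\tilde\gamma}\leq\Phi_\gamma$ there. As $F$ is nondecreasing, it follows that $\Phi_{\tilde\gamma}'-\Phi_\gamma'\leq\tilde\gamma-\gamma$, which proves \eqref{Lip gamma}. For \eqref{diff gamma}, use \eqref{Lip gamma} on $[-\sqrt\eps,0]$ and integrate \eqref{tail} on $[s,-\sqrt\eps]$.
\end{proof}

By \eqref{tail} we can fix $A\geq1$ such that $\Phi_\gamma(-A\eps)\leq\kappa\eps/2$ for all $\gamma$. We say that a solution $u$ is \emph{$(\delta,e,\gamma)$-flat} in $Q_r(X)$ if $u(X)=\eps$ and, for $(y,\tau)\in Q_r(X)$,
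\begin{equation}\label{flat}
\begin{gathered}
|u(y,\tau)-\Phi_\gamma((y-x)\cdot e)|\leq\delta r,\\
u(y,\tau)\leq\kappa\eps\quad\mbox{if }(y-x)\cdot e\leq-\delta r-A\eps.
\end{gathered}
\end{equation}
Here $|e|=1$ and $\gamma\geq0$. This notion is invariant under rescaling. The core of the paper is the following estimate.

\begin{thm}\label{improvement}
Given $\nu\in(0,1)$, $N\geq1$ and $\Lambda>0$, there are $\theta\in(0,1/8)$, $\delta_0>0$ and $C_0$ with the following property. If $u$ is $(\delta,e,\gamma)$-flat in $Q_r(X)$, with $\gamma\leq\Lambda$ and
\[(\eps/r)^N\leq\delta\leq\delta_0,\]
then $u$ is $(\theta^\nu\delta,\tilde e,\tilde\gamma)$-flat in $Q_{\theta r}(X)$ for some $\tilde e,\tilde\gamma$ with $|\tilde e-e|+|\tilde\gamma-\gamma|\leq C_0\delta$.
\end{thm}

\begin{proof}
Normalize so that $X=0$, $r=1$ and $e=e_n$. The constants $\theta$ and $C_0$ are fixed in Step 5 and depend only on $n,\nu,\Lambda$. Suppose that the conclusion fails along a sequence $(u_k,\eps_k,\delta_k,\gamma_k)$ with $\delta_k\to0$. We mostly omit the index $k$, write $\Phi=\Phi_\gamma$, and take $k$ large whenever needed.

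Since $\eps^N\leq\delta$, we have $\eps\to0$ and $\eps^{-1}e^{-c/\sqrt\eps}=o(\delta)$. After passing to a subsequence,
\[\gamma\to b,\qquad \alpha(\gamma)\to a=\sqrt{1+b^2},\]
and $\delta/\eps$ and $\gamma/\delta$ have limits in $[0,\infty]$.

\medskip
{\bf Step 1. The limit away from the front.}
Let $\psi_k=(u-\Phi(x_n))/\delta$, so that $|\psi_k|\leq1$. On compact subsets of $Q_1\cap\{x_n>0\}$ this function is caloric. On compact subsets of $Q_1\cap\{x_n<0\}$ we have $\cH\psi_k\to0$ uniformly, by \eqref{flat}, Lemma \ref{decay} and \eqref{tail}. So we may assume that $\psi_k$ converges locally uniformly in $Q_1\setminus\{x_n=0\}$ to a caloric function $\psi$.

Put $\psi^*(x',x_n,t)=\psi(x',-x_n,t)$. For $x_n>0$ define
\[P_0=\frac{a\psi+b\psi^*}{a^2+b^2},\qquad D_0=\frac{b\psi-a\psi^*}{a^2+b^2}.\]
Extend $P_0$ evenly and $D_0$ oddly in $x_n$. Then $|P_0|,|D_0|\leq2$ and
\begin{equation}\label{split}
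\psi=aP_0+bD_0\ \mbox{ in }\{x_n>0\},\qquad \psi=bP_0+aD_0\ \mbox{ in }\{x_n<0\}.
\end{equation}
The set $\partial_pQ_{1/2}\cap\{x_n=0\}$ has zero caloric measure. Hence $P_0$ and $D_0$, regarded as data on $\partial_pQ_{1/2}$, have caloric extensions $P$ and $D$ to $Q_{1/2}$. Both are bounded by $2$; $P$ is even and $D$ is odd.

Let $\omega=b$ in $\{x_n\geq0\}$ and $\omega=a$ in $\{x_n<0\}$. In Steps 2--4 we prove that
\begin{equation}\label{goal 1}
u=\Phi(x_n+\delta P)+\delta\omega D+o(\delta)\quad\mbox{uniformly in }Q_{1/4},
\end{equation}
and that for every small $\sigma>0$ there is $A_\sigma$ such that, for large $k$,
\begin{equation}\label{goal 2}
u\leq\kappa\eps\quad\mbox{in }Q_{1/4}\cap\{x_n+\delta P\leq-4\sigma\delta-A_\sigma\eps\}.
\end{equation}

We will use the following approximations of $P$ and $D$. Given $\sigma$ and $M>0$, let $\zeta=\zeta(x_n)$ be even and continuous, with $0\leq\zeta\leq1$ and $\zeta=1$ near $0$. Let $P_\pm$ and $\hat D$ be the caloric functions in $Q_{1/2}$ with the continuous boundary values
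\[P_\pm=(1-\zeta)P_0\pm(M\zeta+2\sigma),\qquad \hat D=(1-\zeta)D_0.\]
They are even and odd, respectively. We take the support of $\zeta$ so small that
\begin{equation}\label{approx}
|P_\pm-P|+|\hat D-D|\leq3\sigma\quad\mbox{in }Q_{1/4}.
\end{equation}

\medskip
{\bf Step 2. Barriers.}
Let $\ell=0$ if $b>0$, and let $\ell\in(0,\kappa)$ be any fixed number if $b=0$. Set
\[s_\ell=\Phi^{-1}(\ell\eps),\qquad p=\Phi'(s_\ell),\qquad \chi(s)=\int_{s_\ell}^s\max\{\Phi',p\}^{-2}.\]
Then $p\to p_\infty:=\sqrt{b^2+2F(\ell)}>0$ and $-\eps/p\leq s_\ell<0$.

Let $v$ and $q$ be smooth functions on $\overline{Q_\rho}$, where $\rho<1/2$, both independent of $k$. Define $w$ and $W$ by
\[w=x_n+\delta v,\qquad W=w+\delta q\chi(W).\]
Since $\chi'\leq p^{-2}$, the second equation has a unique solution $W\in C^{1,1}$, and $W-s_\ell$ has the sign of $w-s_\ell$. Put
\[V=\begin{cases}\Phi(W)&\mbox{in }\{w\geq s_\ell\},\\ \Phi(w)+p(W-w)&\mbox{in }\{w<s_\ell\}.\end{cases}\]
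The two expressions agree to first order on $\{w=s_\ell\}$, so $V\in C^{1,1}$. As $\chi$ is affine below $s_\ell$,
\begin{equation}\label{cold V}
V=\Phi(w)+\delta g\,(w-s_\ell)\ \mbox{ in }\{w<s_\ell\},\qquad\mbox{where } g=\frac{q}{p-\delta q/p}.
\end{equation}
Let $S=a$ in $\{x_n\geq0\}$ and $S=p_\infty$ in $\{x_n<0\}$. Then $\chi(W)\to x_n/S^2$ uniformly. Hence, uniformly in $\overline{Q_\rho}$,
\begin{equation}\label{asymptotics}
W=x_n+\delta\Big(v+\frac{x_nq}{S^2}\Big)+o(\delta),\qquad V=\Phi(x_n+\delta v)+\delta\frac{x_nq}{S}+o(\delta).
\end{equation}
Finally, let $\hat V=V$ in $\{w\geq s_\ell\}$ and $\hat V=\min\{V,\kappa\eps\}$ in $\{w<s_\ell\}$.

\smallskip
{\bf Claim 1.} \emph{Assume that $\cH v=0$ and that, on $\overline{Q_\rho}$,
\begin{equation}\label{signs}
\cH(x_nq)>0,\qquad \partial_nv<0\ \mbox{ on }\{x_n=0\},\qquad q<0\ \mbox{ if }b=0.
\end{equation}
Then $\hat V$ is a supersolution of \eqref{eq} for large $k$. If the three inequalities in \eqref{signs} are reversed, then $V$ is a subsolution.}
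\smallskip

Consider first $\{w>s_\ell\}$, where $\chi'=(\Phi')^{-2}$ and $\Phi'\chi''=-2\Phi''\chi'$. With all functions of one variable evaluated at $W$,
\begin{align*}
(1-\delta q\chi')\nabla W&=e_n+\delta\nabla v+\delta\chi\nabla q,\\
(1-\delta q\chi')\cH W&=\delta\big(\chi\cH q-2\chi'\nabla q\cdot\nabla W-q\chi''|\nabla W|^2\big).
\end{align*}
In particular $|\nabla W|^2-1=2\delta(\partial_nv+\chi\partial_nq+q\chi')+O(\delta^2)$. We insert this in
\[\cH V+\beta_\eps(V)=\Phi'\cH W-\Phi''(|\nabla W|^2-1).\]
The two terms $\pm2\delta q\chi'\Phi''$ cancel. Using $\chi=\chi'x_n+o(1)$ and $\cH(x_nq)=x_n\cH q-2\partial_nq$, we obtain
\[\cH V+\beta_\eps(V)=\frac{\delta}{\Phi'}\big(\cH(x_nq)+o(1)\big)-2\delta\Phi''\big(\partial_nv+\chi\partial_nq+O(\delta)\big).\]
Here $p\leq\Phi'\leq1+\Lambda$ and $\Phi''\geq0$. Where $\Phi''\neq0$ we have $s_\ell\leq W\leq0$, so $x_n$ and $\chi$ are $o(1)$. Both terms therefore have the required sign.

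In $\{w<s_\ell\}$, \eqref{cold V} gives
\begin{align*}
\cH V+\beta_\eps(V)={}&\frac{\delta}{p_\infty}\big(\cH(x_nq)+o(1)\big)-2\delta\Phi''(w)\big(\partial_nv+O(\delta)\big)\\
&+\beta_\eps(V)-\beta_\eps(\Phi(w)).
\end{align*}
The second term has the required sign in a fixed neighborhood of $\{x_n=0\}$. Elsewhere it is $o(\delta)$ by \eqref{tail}. If $b>0$, then $V$ and $\Phi(w)$ are negative and the last line vanishes. If $b=0$ and $q>0$, then $V\leq\Phi(w)\leq\ell\eps$ and the last line is nonpositive. If $b=0$ and $q<0$, then $V\geq\Phi(w)$ and the last line is nonnegative wherever $V<2\kappa\eps$.

Constants are supersolutions, and $V=\ell\eps<\kappa\eps$ on $\{w=s_\ell\}$. So under \eqref{signs}, $\hat V$ is locally a supersolution or a minimum of two supersolutions. This proves Claim 1.

\medskip
{\bf Step 3. The case $b>0$.}
Now $p_\infty=b$ and $\hat V=V=\Phi(W)$. Write $u=\Phi(x_n+\delta\varphi_k)$. Then $|\varphi_k|\leq1/\gamma\leq M:=2/b$. By \eqref{split},
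\[\varphi_k\to\psi/S=P_0+\omega D_0/S\]
locally uniformly away from $\{x_n=0\}$. Let $\bar\varphi$ equal $\psi/S$ off this plane and $M$ on it. This function is upper semicontinuous.

The function $P_++\omega\hat D/S$ is continuous on $\overline{Q_{1/2}}$ and is at least $\bar\varphi+2\sigma$ on $\partial_pQ_{1/2}$. Hence it exceeds $\bar\varphi+\sigma$ on $\partial_pQ_\rho$ for some $\rho\in(1/4,1/2)$. Take
\[v=P_+-\eta x_n,\qquad q=ab\,\hat D/x_n-\eta x_n,\]
with $\eta>0$ small depending on $\sigma$ and $b$. These functions are smooth on $\overline{Q_\rho}$, because $\hat D$ is odd, and they satisfy the hypotheses of Claim 1.

Since $ab/S=\omega$, \eqref{asymptotics} shows that $W\geq x_n+\delta\varphi_k$ on $\partial_pQ_\rho$. By comparison, $u\leq V$ in $Q_\rho$. Together with \eqref{approx} and \eqref{asymptotics}, this yields
\[u\leq\Phi(x_n+\delta P)+\delta\omega D+C\sigma\delta\quad\mbox{in }Q_{1/4},\]
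with $C$ independent of $\sigma$. It also yields \eqref{goal 2}, since $V<0$ in $\{w<s_\ell\}$. Using $P_-$ and $-\eta$ gives the matching lower bound. As $\sigma$ is arbitrary, \eqref{goal 1} follows.

\medskip
{\bf Step 4. The case $b=0$.}
Now $a=1$ and $\Phi'$ degenerates below the front, so an extra estimate is needed there.

\smallskip
{\bf Claim 2.} \emph{There is $C_1=C_1(n)$, and for each $\ell\in(0,\kappa)$ there is $M_\ell\geq1$, such that the following holds. For $m$ in any bounded subset of $[M_\ell,\infty)$ and for large $k$, we have in $Q_{3/4}$}
\begin{align}
u&\leq\max\{\Phi(x_n+m\delta),\ell\eps\},\label{c1}\\
u&\leq\Phi(x_n+m\delta)+C_1\delta\,(x_n+m\delta-s_\ell)^-,\label{c2}\\
u&\geq\Phi(x_n-m\delta)-C_1\delta\,(x_n-m\delta-s_\ell)^-.\label{c3}
\end{align}

We prove \eqref{c1} in the larger cylinder $Q_{7/8}$. Take a point where $u>\ell\eps$. If $\delta\leq\ell\eps/2$, then $\Phi(x_n)\geq\ell\eps/2$. So $\Phi'\geq\sqrt{2F(\ell/2)}$ on $[x_n,\infty)$, and $u\leq\Phi(x_n)+\delta\leq\Phi(x_n+M_\ell\delta)$ for large $M_\ell$. If $\delta>\ell\eps/2$, then \eqref{flat} and Lemma \ref{decay} give $x_n\geq-C_\ell\delta$. Since $\Phi'\geq1$ on $[0,\infty)$, we get $u\leq\Phi(x_n)+\delta\leq\Phi(x_n+(C_\ell+1)\delta)$.

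Next let $z=(u-\Phi(x_n+m\delta))^+$, so that $0\leq z\leq\delta$. By \eqref{c1}, $z$ vanishes in $Q_{7/8}\cap\{x_n+m\delta\geq s_\ell\}$, and $u\leq\ell\eps$ in the rest of $Q_{7/8}$. There $z$ is subcaloric, since $\beta$ is nondecreasing on $(-\infty,\kappa]$. The boundary Lipschitz estimate for the heat equation at the plane $\{x_n=s_\ell-m\delta\}$ gives \eqref{c2}.

The function $(\Phi(x_n-m\delta)-u)^+$ is also at most $\delta$. It vanishes in $\{x_n-m\delta\geq s_\ell\}$ once $m\geq1/\sqrt{2F(\ell)}$, and it is subcaloric for the same reason. This gives \eqref{c3} and proves Claim 2.

\smallskip
By \eqref{tail}, $\Phi'\to0$ locally uniformly in $(-\infty,0)$. So Claim 2 implies
\begin{equation}\label{Dirichlet}
|\psi|\leq C_1|x_n|\quad\mbox{in }Q_{3/4}\cap\{x_n<0\}.
\end{equation}
Thus $D_0$, which is the odd extension of $\psi|_{\{x_n<0\}}$, is caloric across $\{x_n=0\}$, and $D=D_0$.

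Let $K=C_1+1$. Given a small $\sigma$, choose $\ell$ so that $p_\infty=\sigma/(2K)$. Then take $M=M_\ell$, and finally choose $\zeta$ as in Step 1. Set
\[v=P_+-\sigma x_n,\qquad q=-\sigma(1+x_n).\]
The hypotheses of Claim 1 hold, and $K\leq-q/p_\infty\leq3K$. On $\partial_pQ_{1/2}$ we have $v+x_nq\geq\psi+\sigma/2$ where $x_n>0$, and $v=M+2\sigma$ where $x_n=0$. By continuity there are $\rho\in(1/4,1/2)$ and $\eta>0$ such that, on $\partial_pQ_\rho$,
\[v+x_nq>\psi\ \mbox{ where }x_n\geq\eta,\qquad v+x_n^+q>M\ \mbox{ where }|x_n|\leq\eta.\]
We check that $u\leq\hat V$ on $\partial_pQ_\rho$.
\begin{itemize}
\item Where $x_n\geq\eta$, this follows from \eqref{asymptotics} and $\psi_k\to\psi$.
\item Where $x_n\leq-\eta$, \eqref{asymptotics} gives $V\geq\Phi(x_n)+\delta(K|x_n|+o(1))$, which exceeds $u$ by \eqref{Dirichlet}. Also $u\leq\kappa\eps$ by \eqref{flat}.
\item Where $|x_n|\leq\eta$ and $w\geq s_\ell$, we have $\chi(W)=x_n^++o(1)$. Hence $W\geq\max\{x_n+M\delta,s_\ell\}$, and \eqref{c1} applies.
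\item Where $|x_n|\leq\eta$ and $w<s_\ell$, use \eqref{c1} and \eqref{c2} with $m$ equal to the value of $v$ at that point. They give $u\leq\ell\eps$ and $u\leq\Phi(w)+C_1\delta(s_\ell-w)$. The last quantity is at most $V$ by \eqref{cold V}.
\end{itemize}
By comparison, $u\leq\hat V$ in $Q_\rho$, and this implies \eqref{goal 2}.

The choice $v=P_-+\sigma x_n$, $q=\sigma(1+x_n)$ gives a subsolution $V\leq u$. The boundary inequality is checked in the same four regions, with \eqref{c3} in place of \eqref{c1} and \eqref{c2}. The two bounds, \eqref{approx} and \eqref{asymptotics} give
\[|u-\Phi(x_n+\delta P)|\leq\delta\,(C\sigma+3Kx_n^-)\quad\mbox{in }Q_{1/4},\]
where $C$ and $K$ do not depend on $\sigma$. Since $|\omega D|\leq C_1x_n^-$, the error in \eqref{goal 1} is at most $C\sigma\delta$ in $\{x_n\geq-\sigma\}$. In $\{x_n\leq-\sigma\}$ it is $o(\delta)$, because there $\Phi(x_n+\delta P)=\Phi(x_n)+o(\delta)$ and $\psi_k\to D$. This proves \eqref{goal 1}.

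\medskip
{\bf Step 5. Conclusion.}
We first replace $A_\sigma$ by $A$. For every $\sigma>0$ and large $k$,
\begin{equation}\label{goal 3}
u\leq\kappa\eps\quad\mbox{in }Q_{1/4}\cap\{x_n+\delta P\leq-\sigma\delta-A\eps\}.
\end{equation}
If $\delta/\eps\to\infty$, this follows from \eqref{goal 2} with a smaller $\sigma$. If $\delta=O(\eps)$, the points not covered by \eqref{goal 2} have $x_n=O(\eps)$. At such points \eqref{goal 1} gives $u\leq\Phi(-A\eps)+o(\eps)\leq\kappa\eps$.

Next we show that $P(0)=0$. By \eqref{goal 1}, $\Phi(\delta P(0))=\eps+o(\delta)$, which excludes $P(0)>0$. If $P(0)<0$, then \eqref{goal 3} and $u(0)=\eps$ force $\delta=O(\eps)$. Then $\Phi\geq\eps/2$ on $[\delta P(0),0]$, so $\Phi'\geq c$ there. This contradicts $\Phi(\delta P(0))=\eps+o(\delta)$.

Put $\xi=\nabla P(0)$ and $d=\partial_nD(0)$. By parity and interior estimates, $\xi_n=0$, $|\xi|+|d|\leq C_2(n)$ and
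\[|P-\xi\cdot x|+|D-dx_n|\leq C_2\theta^2\quad\mbox{in }Q_\theta.\]
Define
\[\tilde e=\frac{e_n+\delta\xi}{|e_n+\delta\xi|},\qquad \tilde\gamma=(\gamma+\delta ad)^+.\]
Then $x\cdot\tilde e=x_n+\delta\xi\cdot x+O(\delta^2)$.

We also have $\tilde\gamma=\gamma+\delta ad+o(\delta)$. This is clear unless $\gamma/\delta$ has a finite limit, in which case $b=0$. At any fixed point with $x_n<0$, Lemma \ref{decay} gives $u\leq o(\delta)$, while \eqref{Lip gamma} and $\Phi_0>0$ give $\Phi(x_n)\geq-\gamma|x_n|$. Hence $D=\psi\leq|x_n|\lim\gamma/\delta$ in $\{x_n<0\}$. This gives $d\geq-\lim\gamma/\delta$, as required.

By \eqref{diff gamma}, $\Phi_{\tilde\gamma}(x\cdot\tilde e)=\Phi(x\cdot\tilde e)+\delta\omega d\,x_n+o(\delta)$. Comparing with \eqref{goal 1},
\[|u-\Phi_{\tilde\gamma}(x\cdot\tilde e)|\leq(1+\Lambda)C_2\theta^2\delta+o(\delta)\quad\mbox{in }Q_\theta.\]
Fix $\theta\in(0,1/8)$ with $2(1+\Lambda)C_2\theta^{1-\nu}\leq1$. The right side is then at most $\theta^{1+\nu}\delta$. Moreover, at a point of $Q_\theta$ where $x\cdot\tilde e\leq-\theta^{1+\nu}\delta-A\eps$, we have $x_n+\delta P\leq-\theta^{1+\nu}\delta/4-A\eps$. So $u\leq\kappa\eps$ there by \eqref{goal 3}.

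Thus the conclusion holds for large $k$ with $C_0=(2+\Lambda)C_2$, which is a contradiction.
\end{proof}

The following lemma passes from the geometric hypothesis \eqref{slab} to \eqref{flat}.

\begin{lem}\label{start}
There is $\Lambda_0=\Lambda_0(n,L)$ such that for each $\eta_0\in(0,1)$ there are $r_0,\delta_*>0$ with the following property. If $u$ satisfies the hypotheses of Theorem \ref{main}, $X\in Q_{3/4}$ and $u(X)=\eps$, then $u$ is $(\eta_0,e_n,\gamma)$-flat in $Q_{r_0}(X)$ for some $\gamma\leq\Lambda_0$.
\end{lem}
\begin{proof}
Consider any sequence of such solutions $u_k$ and points $X_k$, with $\delta_*\to0$. By Proposition \ref{Lip}, a subsequence converges uniformly in $Q_{7/8}$ to a function $U$. By \eqref{slab} and Lemma \ref{decay}, $\beta_{\eps_k}(u_k)\to0$ locally uniformly away from $\{x_n=0\}$. So $U$ is caloric on each side of this plane, nonnegative above it and nonpositive below it. Let $a(x',t)\geq0$ and $b(x',t)\geq0$ be the upper and lower limits of $\partial_nU$ on the plane. By odd reflection of each side, $a$ and $b$ are smooth and bounded by some $\Lambda_0(n,L)$ in $Q_{13/16}$. For the same reason,
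\begin{equation}\label{Taylor}
|U(y,\tau)-a(x',t)y_n^++b(x',t)y_n^-|\leq C(n,L)r^2\quad\mbox{in }Q_r(x',0,t)
\end{equation}
whenever $(x',t)\in Q_{3/4}'$ and $r\leq1/16$.

We show that $a^2-b^2=1$, by the domain variation argument of \cite{CLW1}. The gradients $\nabla u_k$ are bounded and converge off the plane, hence they converge in $L^2_{loc}$. Testing \eqref{eq} with $\phi^2\partial_tu_k$, for a cutoff $\phi$, bounds $\partial_tu_k$ in $L^2_{loc}$. Also $F(u_k/\eps_k)$ tends to $1/2$ above the plane and to $0$ below it. Testing \eqref{eq} with $\phi\,\partial_nu_k$ gives
\[\int\phi\,\partial_tu_k\,\partial_nu_k+\partial_nu_k\nabla u_k\cdot\nabla\phi-\Big(\frac12|\nabla u_k|^2+F(u_k/\eps_k)\Big)\partial_n\phi=0.\]
We pass to the limit and integrate by parts on each side. This leaves $\int_{\{x_n=0\}}(a^2-b^2-1)\phi=0$, as claimed.

Now choose $r_0\leq1/32$ with $8C(n,L)r_0\leq\eta_0$, and let $\gamma_k=b(x_k',t_k)$. The last spatial coordinate of $X_k$ tends to $0$. By Lemma \ref{profile}, $\Phi_{\gamma_k}(s)=\alpha(\gamma_k)s^+-\gamma_ks^-+O(\eps_k)$. So for large $k$, \eqref{Taylor} with $r=2r_0$ gives the first condition in \eqref{flat}. The second follows from \eqref{slab} and Lemma \ref{decay}. Since the sequence was arbitrary, the lemma holds for small $\delta_*$.
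\end{proof}

We can now iterate Theorem \ref{improvement}.

\begin{lem}\label{iteration}
Under the hypotheses of Theorem \ref{main}, let $X\in Q_{3/4}$ and $u(X)=\eps$. There are a unit vector $e$ with $|e-e_n|\leq1/10$ and a number $\gamma\in[0,\Lambda_0+1]$ such that, for $\eps\leq r\leq r_0$, the solution $u$ is $(C_3r^\mu,e,\gamma)$-flat in $Q_r(X)$. The constants $r_0$ and $C_3$ depend only on $n,\beta,L,\mu,\lambda$.
\end{lem}
\begin{proof}
Fix $\nu\in(\mu,1)$, and then $N$ so large that
\[\frac{N(1+\nu)}{N+\nu}\geq1+\mu.\]
Apply Theorem \ref{improvement} with $\Lambda=\Lambda_0+1$. Choose $\eta_0\leq\min\{\delta_0,1/2\}$ with $C_0\eta_0/(1-\theta^\nu)\leq1/10$, and take $r_0$ from Lemma \ref{start}. Put $r_j=\theta^jr_0$ and $\eta_j=\theta^{j\nu}\eta_0$. Let $J$ be the first index for which $(\eps/r_J)^N>\eta_J$.

By induction, $u$ is $(\eta_j,e^j,\gamma_j)$-flat in $Q_{r_j}(X)$ for all $j\leq J$, with $e^0=e_n$ and
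\[|e^{j+1}-e^j|+|\gamma_{j+1}-\gamma_j|\leq C_0\eta_j\quad\mbox{for }j<J.\]
The choice of $\eta_0$ keeps $\gamma_j\leq\Lambda$. Set $e=e^J$ and $\gamma=\gamma_J$. Summing these inequalities and using \eqref{Lip gamma}, we see that $u$ is $(C\eta_j,e,\gamma)$-flat in $Q_{r_j}(X)$ for all $j\leq J$.

Given $r\in[\eps,r_0]$, let $j\leq J$ be the largest index with $r_j\geq r$. It suffices to show that $\eta_jr_j\leq Cr^{1+\mu}$. If $j<J$, this holds because $r_j\leq r/\theta$. If $j=J$, the definition of $J$ gives $r_J^{N+\nu}\leq C\eps^N$, so
\[\eta_Jr_J\leq Cr_J^{1+\nu}\leq C\eps^{1+\mu}\leq Cr^{1+\mu}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Estimate \eqref{expansion} is contained in Lemma \ref{iteration} for $r\leq r_0$, and it is trivial for larger $r$. It remains to treat the level sets. Fix $r_*\leq r_0$ with $C_3r_*^\mu\leq1/10$, put $K=4A+4$, and take $\delta_*$ much smaller than $r_*/K$. For $X\in Q_{3/4}\cap\{u=\eps\}$, let $e,\gamma$ be as in Lemma \ref{iteration}, and write
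\[\pi(y)=(y-x)\cdot e,\qquad \pi_s=\Phi_\gamma^{-1}(s\eps)\in[-A\eps,0]\quad\mbox{for }s\in[\lambda,1].\]

\emph{The scale $\eps$.} Let $Z(y,\tau)=\eps^{-1}(u-\Phi_\gamma\circ\pi)(x+\eps y,t+\eps^2\tau)$. In $Q_{4K}$ we have $|Z|\leq C\eps^\mu$ and $|\cH Z|\leq C|Z|$. Interior estimates give
\begin{equation}\label{micro}
\|Z\|_{C^{1+\mu}(Q_{2K})}\leq C\eps^\mu.
\end{equation}
By \eqref{first integral}, it follows that
\begin{equation}\label{monotone}
\partial_nu\geq c>0\quad\mbox{in }Q_{2K\eps}(X)\cap\{u\geq\lambda\eps\}.
\end{equation}

\emph{The level sets are graphs.} Fix $(x',t)\in Q_{5/8}'$ and consider the vertical segment of $Q_{3/4}$ over this point. By \eqref{slab}, $u$ takes the value $\eps$ on it. By \eqref{monotone}, $\partial_nu>0$ wherever this happens, so it happens at exactly one point $X$.

Suppose that $u=s\eps$, with $s\in[\lambda,1)$, at the point of the segment at distance $d$ below $X$. By \eqref{slab} and Lemma \ref{decay}, $d\leq2\delta_*+C\eps\leq r_*/2$. Since $s>\kappa$, Lemma \ref{iteration} with $r=\max\{2d,\eps\}$ gives $9d/10\leq r/10+A\eps$. Hence $d<K\eps$, and \eqref{monotone} shows that there is exactly one such point. This defines $h_s$ on $Q_{5/8}'$, with $|h_s-h_1|\leq K\eps$.

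\emph{The H\"older estimate.} Let $(x',t)\in Q_{9/16}'$, let $X$ be as above, and let $\eps\leq r\leq r_*/(2K)$. Apply Lemma \ref{iteration} in $Q_{2Kr}(X)$. Over $Q_r'(x',t)$ it gives $u>\eps$ at height $x_n+Kr$ and $u\leq\kappa\eps$ at height $x_n-Kr$. So the graph of $h_s$ over $Q_r'(x',t)$ lies in $Q_{2Kr}(X)$. With $E=C_3(2Kr)^{1+\mu}$, its points satisfy
\[|\Phi_\gamma(\pi)-s\eps|\leq E,\qquad \pi\geq-E-A\eps.\]
If $E\leq\lambda\eps/2$, then $\Phi_\gamma'\geq c$ between $\pi$ and $\pi_s$. If $E>\lambda\eps/2$, then $|\pi|+|\pi_s|\leq CE$. In both cases $|\pi-\pi_s|\leq CE$. Thus $h_s$ differs by at most $Cr^{1+\mu}$ on $Q_r'(x',t)$ from an affine function of the space variables.

The same is true for $r\leq\eps$. Indeed, in the variables of $Z$ the level set is given by $y\cdot e+z=\pi_s/\eps$, where
\[z=Z\int_0^1\Big(\gamma^2+2F\big(\eps^{-1}\Phi_\gamma(\eps y\cdot e)+\vartheta Z\big)\Big)^{-1/2}d\vartheta.\]
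Since $F\in C^{1,1}$, \eqref{micro} bounds the $C^{1+\mu}$ norm of $z$ by $C\eps^\mu$ on $Q_{2K}\cap\{\Phi_\gamma(\eps y\cdot e)\geq\lambda\eps/2\}$. We apply the implicit function theorem and scale back. This bounds the $C^{1+\mu}$ seminorm of $h_s$ on $Q_\eps'(x',t)$ by $C$.

So $h_s$ is approximated by affine functions, with error $Cr^{1+\mu}$, at every point and every small scale. Campanato's characterization of H\"older spaces completes the proof.
\end{proof}

For the corollaries we need to know that a change of sign forces flatness at large scales.

\begin{lem}\label{blow down}
Let $U$ be a solution of \eqref{eq} with $\eps=1$ in $\R^n\times(-\infty,0]$, or a locally uniform limit on this set of solutions with $\eps\to0$. Assume that $U$ satisfies \eqref{growth} and takes both signs. Then, along some sequence $R\to\infty$,
\[R^{-1}U(Rx,R^2t)\to a(x\cdot e)^+-b(x\cdot e)^-\]
locally uniformly in $\R^n\times(-\infty,0]$, where $a,b>0$ and $|e|=1$.
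\end{lem}
\begin{proof}
By Proposition \ref{Lip} and scaling, $U$ is globally Lipschitz for the parabolic distance. For $\tau>0$ put
\[f_\pm^\tau(y)=U^\pm(\sqrt{2\tau}\,y,-\tau),\qquad I_\pm(\tau)=\int(f_\pm^\tau)^2dG.\]
As in \cite{C1}, we test $\cH(U^\pm)^2\leq-2|\nabla U^\pm|^2$ against the backward heat kernel. This shows that $I_\pm$ is nondecreasing, hence positive for large $\tau$, and that for such $\tau$
\begin{equation}\label{frequency}
\frac{d\log I_\pm}{d\log\tau}\geq\cR(f_\pm^\tau)
\end{equation}
in the sense of distributions. By Proposition \ref{BKP}, $\tau^{-2}I_+I_-$ is nondecreasing. By \eqref{growth}, $I_\pm\leq C\tau$ for $\tau\geq1$. So $\tau^{-2}I_+I_-$ has a finite positive limit, and $I_\pm\geq c\tau$ for large $\tau$.

Now replace $U$ by a subsequential limit of its rescalings. The new function is caloric where it does not vanish, and it satisfies \eqref{frequency}. Moreover $c\tau\leq I_\pm\leq C\tau$ for all $\tau>0$, and $\tau^{-2}I_+I_-$ is constant. Hence $\cR(f_+^\tau)+\cR(f_-^\tau)=2$ for a.e. $\tau$.

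For such $\tau$ the pair $f_\pm^\tau$ is extremal in Proposition \ref{BKP}. Variations supported in $\{f_\pm^\tau>0\}$ give $-\Delta f_\pm^\tau+y\cdot\nabla f_\pm^\tau=\cR(f_\pm^\tau)f_\pm^\tau$ in this set. By the heat equation, this means that for a.e. $t<0$
\[x\cdot\nabla U+2t\,\partial_tU=\cR(f_\pm^{-t})\,U\quad\mbox{in }\{U^\pm>0\}.\]
The coefficient lies in $[0,2]$ and does not depend on $x$. Integrating along the curves $r\mapsto(rx,r^2t)$, we find that $f_\pm^\tau$ is a positive multiple of $f_\pm^1$. So $\cR(f_\pm^\tau)$ is a constant $\cR_\pm$, and $f_\pm^\tau=\tau^{\cR_\pm/2}f_\pm^1$. The bounds on $I_\pm$ force $\cR_\pm=1$.

Choose $m>0$ so that $f=f_+^1-mf_-^1$ has Gaussian mean zero. Then $\cR(f)=1$, which is the case of equality in the Gaussian Poincar\'e inequality. Hence $f$ is linear, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Liouville}]
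By Lemma \ref{blow down}, $u(\cdot,0)$ takes the value $1$ at some point, which we move to the origin. Along the sequence given by that lemma, and after a rotation, the functions $R^{-1}u(Rx,R^2t)$ satisfy the hypotheses of Theorem \ref{main}, with $\eps=1/R$ and a fixed $L$. Fix $K\geq1$ and use \eqref{expansion} at the origin with $r=K/R$. In the original variables it reads
\[|u-\Phi_{\gamma_R}(x\cdot e_R)|\leq CK^{1+\mu}R^{-\mu}\quad\mbox{in }Q_K,\]
where $\gamma_R\leq C$ and $e_R$ do not depend on $K$. Letting $R\to\infty$ along a subsequence gives $u=\Phi_\gamma(x\cdot e)$. Since $u$ takes negative values, $\gamma>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{limit}]
By Proposition \ref{Lip}, the rescalings of $u$ at $X_0$ are uniformly Lipschitz. By hypothesis, a sequence of them converges to a function $U$ with $U(0)=0$ which is negative somewhere in $\{t\leq0\}$. Since $U$ is subcaloric, the strong maximum principle shows that $U$ is also positive somewhere in $\{t\leq0\}$. By a diagonal argument, $U$ is a limit of solutions with $\eps\to0$.

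Lemma \ref{blow down} therefore provides rescalings of $u$ at $X_0$ which, after a rotation, are arbitrarily close in $Q_2$ to $ax_n^+-bx_n^-$, with $a,b>0$. We may thus assume that $u>0$ in $\overline{Q_1}\cap\{x_n\geq\delta_*\}$ and $u<0$ in $\overline{Q_1}\cap\{x_n\leq-\delta_*\}$. By continuity this remains true after moving the cylinder slightly forward in time, so that $X_0$ lies in the interior of $Q_{1/4}$. Then $u_k$ satisfies \eqref{slab} for large $k$.

Apply Theorem \ref{main} with $\lambda=1/2$ and an exponent larger than $\mu$. Along a subsequence, the graphs $\{u_k=\eps_k\}$ and $\{u_k=\eps_k/2\}$ converge in $C^{1+\mu}$ to the same graph. Above it, $u$ is nonnegative and caloric. Below it, $u$ is nonpositive and caloric, by Lemma \ref{decay}. The strong maximum principle makes both signs strict in $Q_{1/4}$. So the graph is $\{u=0\}$ there, and the whole sequence converges.

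Passing to the limit in \eqref{expansion}, we get at each point $X$ of this graph
\[u(y,\tau)=\alpha(\gamma)\big((y-x)\cdot e\big)^+-\gamma\big((y-x)\cdot e\big)^-+O(r^{1+\mu})\quad\mbox{in }Q_r(X),\]
for some $e$ and $\gamma$. Since $\alpha(\gamma)^2-\gamma^2=1$, this gives \eqref{FBC}.
\end{proof}

\begin{rmk}\label{general}
Both corollaries hold without \eqref{first order}. In their proofs, Theorem \ref{main} is applied only to solutions as close as we wish to a fixed function $ax_n^+-bx_n^-$ with $b>0$. Lemma \ref{start} then gives $\gamma\geq b/2$, and for small $\eta_0$ all slopes in Lemma \ref{iteration} are at least $b/4$. For such slopes \eqref{tail} holds with constants depending on $b$, because $\Phi_\gamma$ is negative and affine on $(-\infty,-4\eps/b)$. Step 4 does not occur, so the monotonicity of $\beta$ is never used. Finally, $u$ is negative at every point where Lemma \ref{decay} was applied.
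\end{rmk}

\end{document}
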